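\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,margin=1.5in]{geometry}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rk}{\operatorname{rk}_2}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\tqed}{\leavevmode\unskip\nobreak\hfill\quad\hbox{$\triangleleft$}}

\begin{document}

\title{A gap in the $2$-rank of symmetry of exotic spheres}
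\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $(\bbZ/2)^r$ acts smoothly and effectively on a homotopy $n$-sphere no odd multiple of which bounds a parallelizable manifold, then $r\leq n/2+o(n)$. For every other exotic sphere of dimension $n\not\equiv 1\pmod 4$, the largest possible $r$ is exactly $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a homotopy sphere of dimension $n\geq 5$, and let $\rk(\Sigma)$ be the largest rank of an elementary abelian $2$-group acting smoothly and effectively on $\Sigma$. The standard sphere has $\rk(S^n)=n+1$. This paper addresses the question of which exotic spheres come close to that value. We show that in large dimensions $n\not\equiv 1\pmod 4$ there are just two possibilities for an exotic sphere. Either an odd multiple of $\Sigma$ bounds a parallelizable manifold and $\rk(\Sigma)=n$, or no odd multiple does and $\rk(\Sigma)\leq n/2+o(n)$. The upper bound holds in all congruence classes of $n$.

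The symmetry of exotic spheres has a long history. For connected groups, Hsiang--Hsiang \cite{HH69} showed that a homotopy sphere with a sufficiently large group of symmetries bounds a parallelizable manifold, and Lawson--Yau \cite{LY74} showed that only tori can act on a sphere with nonzero $\alpha$-invariant. Finite groups behave differently, since one may form connected sums along a free orbit. Actions of elementary abelian $2$-groups on homotopy spheres were considered by Schultz \cite{Sch72}, who went on to develop homotopy-theoretic obstructions to actions of finite groups \cite{Sch74,Sch75}. Recently Kuhn--Quigley--Wang \cite{KQW26} have related actions of cyclic groups of odd prime order to the forgetful map on equivariant stable stems. We are not aware of an earlier bound $\rk(\Sigma)\leq cn$ with $c<1$ that applies to all the spheres above.

As in the work of Schultz and of Kuhn--Quigley--Wang, an action of a group $A$ with tangent representation $V$ at a fixed point forces a class in the $n$th stable stem to extend over the Thom space $BA^V$. The difficulty is that almost nothing is known about this class. We prove that when the rank of $A$ exceeds $n/2$ by a sublinear amount, no nonzero $2$-primary class extends. The main ingredient is a vanishing theorem for restriction maps in the Bredon cohomology of representation spheres. It shows that each passage to a suitable subgroup of index $2$ raises a combination of the Postnikov, Adams--Novikov, and $2$-adic filtrations. The first of these can absorb about $n/2$ steps, and the nilpotence theorem implies that the other two can absorb only $o(n)$.

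The homotopical results are stated in Subsection \ref{ssec:hsummary}, and the geometric results in Subsection \ref{ssec:gsummary}.

\subsection{Conventions}

The following notation is in force everywhere below.

(1)~~ The letter $A$ denotes an elementary abelian $2$-group of rank $r$, and $A^\vee=\Hom(A,\{\pm 1\})$ is regarded as an $\bbF_2$-vector space. The letter $V$ denotes a real representation $\lambda_1\oplus\cdots\oplus\lambda_n$ with $n\geq 1$ and $\lambda_i\in A^\vee$. Repeated and trivial characters are allowed.

(2)~~ We write $S^V$ for the one-point compactification of $V$, and $BA^V=EA_+\wedge_A S^V$ for the Thom space. The inclusion of a fiber is $\iota\colon S^n\to BA^V$.

(3)~~ All spectra are localized at $2$, including the sphere spectrum $\bbS$. For a pointed space $X$ we set $\pi^0(X)=[\Sigma^\infty X,\bbS]$.

(4)~~ We write $g(n)$ for the largest Adams--Novikov filtration of a nonzero element of $\pi_m\bbS$ with $m\leq n$. One has $1\leq g(n)\leq n$. Hopkins and Smith deduced from the nilpotence theorem \cite{DHS88} that
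\[
g(n)=o(n);
\]
see \cite{Mat18} for a proof, and also \cite[Section 2]{Bur22}.

(5)~~ We write $\Theta_n$ for the finite group of oriented homotopy $n$-spheres, and $bP_{n+1}\subset\Theta_n$ for the subgroup of those which bound parallelizable manifolds \cite{KM63}. Actions on manifolds are smooth.

\section{Stable cohomotopy}

\subsection{Summary}\label{ssec:hsummary}

This section is devoted to the following result.

\begin{theorem}\label{thm:cohomotopy}
Suppose that $V$ is faithful and that
\[
r\geq \tfrac12 n+3g(n)+\log_2 n+2.
\]
Then $\iota^\ast\colon \pi^0(BA^V)\to\pi_n\bbS$ is zero.
\tqed
\end{theorem}

\begin{ex}\label{ex:sharp}
The coefficient $\frac12$ cannot be lowered. Let $A\subset SU(4m-1)$ be the group of real diagonal matrices, and let $V=\bbC^{4m-1}\oplus\bbR$. Thus $n=8m-1$ and $r=(n-3)/2$. As $V$ is spin, the Thom isomorphism shows that a generator of $\pi_n SO$ extends to a map $BA^V\to SO$. Composing with $J\colon SO\to SG\simeq Q_0S^0$, we find that the image of $\iota^\ast$ contains the image of $J$, which is nonzero.
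\tqed
\end{ex}

By a \emph{coefficient system} we mean a contravariant functor $M$ from the poset of subgroups of $A$ to abelian groups. Equivalently, $M$ is a Bredon coefficient system on which all Weyl groups act trivially. Theorem \ref{thm:cohomotopy} rests on the following.

\begin{theorem}\label{thm:bredon}
Let $\lambda$ be a nontrivial character occurring in $V$, and let $B=\ker(\lambda)$. For every coefficient system $M$ of $\bbF_2$-vector spaces, the restriction
\[
\widetilde H^\ast_A(S^V;M)\to\widetilde H^\ast_B(S^V;M)
\]
in Bredon cohomology is zero.
\tqed
\end{theorem}

\begin{rmk}
For constant coefficients these groups are known, by work of Swartz \cite{Swa02} and Holler--Kriz \cite{HK17}. Like Swartz, we argue by deletion and contraction. We need nonconstant coefficients, which we handle by keeping track of an additional filtration.
\tqed
\end{rmk}

Theorem \ref{thm:bredon} is proved in Subsections \ref{ssec:orthants} and \ref{ssec:restrictions}. We apply it to a truncated Adams--Novikov tower in Subsection \ref{ssec:towers}, and deduce Theorem \ref{thm:cohomotopy} in Subsection \ref{ssec:torsion}.

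\subsection{Orthants}\label{ssec:orthants}

Let $(\lambda_i)_{i\in F}$ be a finite family of characters of $A$. For $S\subset F$, put
\[
O_S=\coker\left((\lambda_i)_{i\in S}\colon A\to\{\pm1\}^S\right).
\]
This is the set of $A$-orbits of open orthants in $\bigoplus_{i\in S}\lambda_i$. Define a chain complex $K(A,F)$ by
\[
K_m(A,F)=\bigoplus_{|S|=m}\bbF_2[O_S],
\]
with differential the sum of the maps induced by the projections $O_S\to O_{S\setminus\{i\}}$. Call $S$ \emph{spanning} if $(\lambda_i)_{i\in S}$ has the same span as $(\lambda_i)_{i\in F}$. The subsets which are not spanning index a subcomplex, and we write $\overline K(A,F)$ for the quotient.

The projections are group homomorphisms, so both complexes are filtered by the powers of the augmentation ideals of the group algebras $\bbF_2[O_S]$. This filtration is finite. We indicate its $d$th stage by a superscript $(d)$, and the quotient of the $d$th stage by the next by $\gr^d$.

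\begin{lemma}\label{lem:pure}
Let $j$ be the dimension of the span of $(\lambda_i)_{i\in F}$. Then the homology of each of $\gr^dK(A,F)$ and $\gr^d\overline K(A,F)$ is concentrated in degree $d+j$.
\end{lemma}
\begin{proof}
We induct on $|F|$. If $F$ is empty, both complexes are $\bbF_2$ in degree and filtration $0$. Otherwise choose $e\in F$, and put $F'=F\setminus\{e\}$.

Suppose that $\lambda_e$ is trivial. Then $O_{S\cup\{e\}}=O_S\times\{\pm1\}$ for $S\subset F'$, so there are isomorphisms of filtered complexes
\[
K(A,F)\cong K(A,F')\otimes L,\qquad \overline K(A,F)\cong\overline K(A,F')\otimes L,
\]
where $L$ is the augmentation $\bbF_2[\{\pm1\}]\to\bbF_2$ placed in degrees $1$ and $0$. The complex $\gr^0L$ is acyclic, $\gr^1L=\bbF_2[1]$, and the other graded pieces vanish. The claim follows from the K\"unneth formula.

Now suppose that $\lambda_e$ is nontrivial, with kernel $B$. The restrictions to $B$ of the characters indexed by $F'$ span a space of dimension $j-1$. For $S\subset F'$, the inclusion $\{\pm1\}^S\subset\{\pm1\}^{S\cup\{e\}}$ induces an isomorphism
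\begin{equation}\label{eq:contract}
\coker\left(B\to\{\pm1\}^S\right)\cong O_{S\cup\{e\}},
\end{equation}
and $S$ is spanning for $(B,F')$ if and only if $S\cup\{e\}$ is spanning for $(A,F)$. We obtain a short exact sequence
\[
0\to K(A,F')\to K(A,F)\to K(B,F')[1]\to 0,
\]
which remains exact after applying $\gr^d$. If $F'$ is spanning, there is a similar sequence for $\overline K$. By induction, $\gr^d$ of the outer terms of both sequences has homology only in degree $d+j$, and we are done.

If $F'$ is not spanning, then every spanning set contains $e$. Thus $\overline K(A,F)\cong\overline K(B,F')[1]$, and induction applies. Moreover, some element of $A$ lies in $\ker(\lambda_i)$ for all $i\in F'$ but not in $\ker(\lambda_e)$. It follows that $O_{S\cup\{e\}}\to O_S$ is an isomorphism for each $S\subset F'$. So $K(A,F)$ is the cone of an isomorphism of filtered complexes, and $\gr^dK(A,F)$ is acyclic.
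\end{proof}

\subsection{Restrictions}\label{ssec:restrictions}

Return to $V=\lambda_1\oplus\cdots\oplus\lambda_n$. For $S\subset\{1,\ldots,n\}$, let $W_S\subset A^\vee$ be the span of $(\lambda_i)_{i\in S}$. Subspaces of this form will be called \emph{flats}. For a flat $W$, put $F_W=\{i:\lambda_i\in W\}$.

We work in the category of covariant functors from the poset of flats to $\bbF_2$-vector spaces. A coefficient system $M$ of $\bbF_2$-vector spaces gives such a functor, by $W\mapsto M(W^\perp)$. Let $P_W$ be the projective functor represented by $W$, so that $P_W(W')$ is $\bbF_2$ if $W\subset W'$ and is zero otherwise. Define a complex $C$ by
\[
C_m=\bigoplus_{|S|=m}P_{W_S}\otimes\bbF_2[O_S],
\]
with differential and filtration determined by $C(W)=K(A,F_W)$.

Fix $e$ with $\lambda_e$ nontrivial, and put $B=\ker(\lambda_e)$. Let $D$ be the quotient of $C$ by the subcomplex indexed by the sets $S$ with $e\notin S$. If $e\in S$, let $t_e\in O_S$ be the class of the sign change in the $e$th coordinate. As $t_e$ maps to $1$ in $O_{S\setminus\{e\}}$, multiplication by $1+t_e$ defines a chain map
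\[
f\colon D\to C,\qquad\text{with}\qquad f(D^{(d)})\subset C^{(d+1)}\text{ for all }d.
\]

\begin{lemma}\label{lem:cells}
The restriction $\widetilde H^\ast_A(S^V;M)\to\widetilde H^\ast_B(S^V;M)$ is the map on cohomology induced by $f^\ast\colon\Hom(C,M)\to\Hom(D,M)$.
\end{lemma}
\begin{proof}
Give $S^{\lambda_i}$ the cell structure with vertices $0$ and $\infty$ and two edges, and give $S^V$ the resulting structure as a smash product. Apart from the basepoint, its cells are the open orthants in the coordinate subspaces. Those with support $S$ have stabilizer $W_S^\perp$, and their orbits are indexed by $O_S$. So the reduced Bredon cochain complex is $\Hom(C,M)$.

The group $B$ acts trivially on $S^{\lambda_e}$, so over $B$ we may instead give this factor the structure with one vertex and one edge. The cells of $S^V$ are then of the form $\sigma\times\bbR$, where $\sigma$ is an orthant whose support does not contain $e$. By \eqref{eq:contract}, the resulting $B$-equivariant cochain complex is $\Hom(D,M)$. The subdivision chain map sends $\sigma\times\bbR$ to the sum of its two halves, and these differ by $t_e$.
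\end{proof}

\begin{lemma}\label{lem:hom}
Every chain map $\gr^dD\to C^{(d+1)}$ is nullhomotopic.
\end{lemma}
\begin{proof}
Filter $\gr^dD$ by the dimension of $W_S$. This is a finite, degreewise split filtration by subcomplexes. Its subquotients are sums of the complexes
\[
P_W\otimes\gr^d\overline K(B,F_W\setminus\{e\})[1],
\]
where $W$ is a flat containing $\lambda_e$. By Lemma \ref{lem:pure}, this complex is homotopy equivalent to a sum of copies of $P_W[d+\dim W]$. It therefore suffices to show that the group of homotopy classes
\[
\left[P_W[d+\dim W],\,C^{(d+1)}\right]=H_{d+\dim W}\left(K(A,F_W)^{(d+1)}\right)
\]
vanishes. By Lemma \ref{lem:pure} again, the graded pieces of $K(A,F_W)^{(d+1)}$ have homology only in degrees at least $d+1+\dim W$.
\end{proof}

\begin{prop}\label{prop:null}
The map $f$ is nullhomotopic.
\end{prop}
\begin{proof}
We show by downward induction on $d$ that $f$ is homotopic to a chain map $f_d$ which vanishes on $D^{(d)}$ and satisfies $f_d(D^{(c)})\subset C^{(c+1)}$ for all $c$. For large $d$ we may take $f_d=f$, and the case $d=0$ is the proposition.

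Given $f_{d+1}$, Lemma \ref{lem:hom} provides a nullhomotopy $\overline h$ of the induced map $\gr^dD\to C^{(d+1)}$. Splitting the filtration of each vector space $\bbF_2[O_S]$ gives a degreewise map $D\to\gr^dD$ which extends the quotient map on $D^{(d)}$. Let $h$ be its composite with $\overline h$, and put $f_d=f_{d+1}+\partial h+h\partial$. Then $f_d$ vanishes on $D^{(d)}$. For $c<d$ we have $f_d(D^{(c)})\subset C^{(c+1)}$, because $\partial h+h\partial$ takes values in $C^{(d+1)}$.
\end{proof}

Lemma \ref{lem:cells} and Proposition \ref{prop:null} prove Theorem \ref{thm:bredon}.

\subsection{Towers}\label{ssec:towers}

Let $I$ be the fiber of the unit $\bbS\to BP$, and let $Y_s$ be the cofiber of $I^{\wedge s}\to\bbS$. Smashing together $s$ copies of the unit gives a cube with total fiber $I^{\wedge s}$, so that
\[
Y_s\simeq\lim_{\emptyset\neq J\subset\{1,\ldots,s\}}BP^{\wedge J}.
\]
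Here and below, limits are homotopy limits. We shall filter this by applying Postnikov towers termwise, a device familiar from \cite{GIKR22}.

Let $E$ be a contravariant functor from the orbit category of $A$ to spectra. It extends to pointed finite $A$-CW complexes, taking homotopy colimits to limits and $A/H_+$ to $E(A/H)$. For a subgroup $B\subset A$ we abbreviate
\[
E[B]=E(A/B_+\wedge S^V).
\]
These spectra are related by restriction maps, and for the trivial subgroup we have $E[1]=\Sigma^{-n}E(A/1)$. If $E$ takes Eilenberg--MacLane values, with $\pi_0E$ a coefficient system $M$, then $\pi_{-i}E[B]=\widetilde H^i_B(S^V;M)$. Postnikov truncations of such functors are formed objectwise.

We apply this to the function spectra
\[
E_J(A/H)=F\left((EA/H)_+,BP^{\wedge J}\right).
\]
The ring $BP^\ast(BH)$ is concentrated in even degrees and is Landweber flat, so in particular is torsion-free \cite{Lan70,RWY98}. As $BP^{\wedge J}$ is a product of even suspensions of $BP$, the groups $\pi_\ast E_J(A/H)$ are also even and torsion-free. Since $A$ is abelian, each deck transformation of $EA/H$ is homotopic to the identity. Hence each $\pi_iE_J$ is a coefficient system in our sense.

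\begin{prop}\label{prop:tower}
Let $s,v\geq1$, and put $w=\lceil(n+s)/2\rceil$. If $V$ is faithful and $r\geq s+w+v-2$, then the composite
\[
\pi^0(BA^V)\xrightarrow{\iota^\ast}\pi_n\bbS\to\pi_n(Y_s/2^v)
\]
is zero.
\end{prop}
\begin{proof}
For $B\subset A$ and integers $0\leq a\leq s$, $0\leq b\leq w$, $0\leq c\leq v$, define
\[
\Phi_B(a,b,c)=\Big(\lim_{1\leq|J|\leq a}(\tau_{<2b}\tau_{\geq0}E_J)[B]\Big)\Big/2^c.
\]
This is a tower in each variable, is natural for restriction in $B$, and vanishes if $abc=0$. For $a,b,c\geq1$, consider the cube formed by its values on $\{a,a-1\}\times\{b,b-1\}\times\{c,c-1\}$. As $\pi_\ast E_J$ is even and torsion-free, the total fiber of this cube is
\[
G_B(a,b,c)=\prod_{|J|=a}\Sigma^{2b-a-1}H\left((\pi_{2b-2}E_J)/2\right)[B].
\]
Its homotopy groups are Bredon cohomology groups of $S^V$, with coefficients in systems of $\bbF_2$-vector spaces.

Let $\Phi_B^p$ be the limit of the $\Phi_B(a,b,c)$ over $a+b+c\leq p$. These limits form a tower with
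\[
\Phi_B^2=0,\qquad\Phi_B^{s+w+v}=\Phi_B(s,w,v),
\]
and the fiber of $\Phi_B^p\to\Phi_B^{p-1}$ is the product of the $G_B(a,b,c)$ with $a+b+c=p$.

As $V$ is faithful, there is a chain $A=A_0\supset A_1\supset\cdots\supset A_r=1$ in which $A_{i+1}$ is the kernel of a nontrivial character of $A_i$ occurring in $V$. We claim that
\[
\pi_0\Phi_A^{i+2}\to\pi_0\Phi_{A_i}^{i+2}
\]
is zero for $0\leq i\leq s+w+v-2$. This is clear for $i=0$. If it holds for $i$, then the restriction to $A_i$ of any class in $\pi_0\Phi_A^{i+3}$ lifts to the fiber of $\Phi_{A_i}^{i+3}\to\Phi_{A_i}^{i+2}$. By Theorem \ref{thm:bredon}, this lift restricts to zero over $A_{i+1}$. This proves the claim, and consequently
\begin{equation}\label{eq:zero}
\pi_0\Phi_A(s,w,v)\to\pi_0\Phi_1(s,w,v)\quad\text{is zero.}
\end{equation}

Now take $y\in\pi^0(BA^V)$. It determines a class in $\pi_0\lim_JE_J[A]$. Because $S^V$ is a space, the map $(\tau_{\geq0}E_J)[A]\to E_J[A]$ is an equivalence after applying $\Omega^\infty$, and the same is then true of its limit over $J$. So $y$ determines a class in $\pi_0\Phi_A(s,w,v)$. Its restriction to
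\[
\pi_0\Phi_1(s,w,v)=\pi_n\Big(\big(\lim_J\tau_{<2w}BP^{\wedge J}\big)/2^v\Big)
\]
is the image of $\iota^\ast y$, and this vanishes by \eqref{eq:zero}. Finally, the fiber of
\[
Y_s/2^v\to\big(\lim_J\tau_{<2w}BP^{\wedge J}\big)/2^v
\]
is $(\lim_J\tau_{\geq2w}BP^{\wedge J})/2^v$, which has homotopy only in degrees at least $2w-s+1>n$. This map is therefore injective on $\pi_n$, and the proposition follows.
\end{proof}

\subsection{Torsion}\label{ssec:torsion}

It remains to choose $s$ and $v$ so that $Y_s/2^v$ detects all of $\pi_n\bbS$. We use the following theorem of Burklund \cite[Proposition 2.5, Corollary 2.6]{Bur22}: for $u\geq1$, the group $E_2^{j,2u}$ in the Adams--Novikov spectral sequence of $\bbS$ is killed by $2^{2+\nu_2(u)}$, where $\nu_2$ is the $2$-adic valuation. The argument below adapts his bound on the exponent of $\pi_n\bbS$ to $Y_s$.

\begin{lemma}\label{lem:inject}
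Put $s=g(n)+1$ and $v=\lfloor\frac32s+\log_2n\rfloor$. Then $\pi_n\bbS\to\pi_n(Y_s/2^v)$ is injective.
\end{lemma}
\begin{proof}
We first show that $2^v$ kills the torsion subgroup of $\pi_nY_s$. This group is computed by the Adams--Novikov spectral sequence with the rows $j\geq s$ deleted. In filtration $j\leq s-2$, its associated graded is a subquotient of $E_2^{j,n+j}$. In filtration $s-1$, it is the quotient of $E_1^{s-1,n+s-1}$ by a subgroup lying between the $d_1$-boundaries and the $d_1$-cycles. The next row $E_1^{s,\ast}$ is torsion-free, so the torsion in this quotient is a subquotient of $E_2^{s-1,n+s-1}$. Thus the torsion subgroup of $\pi_nY_s$ has a filtration by subquotients of the groups $E_2^{j,n+j}$ with $0\leq j\leq s-1$.

These groups vanish if $j=0$ or $n+j$ is odd. The remaining values of $u=(n+j)/2$ are $m\leq s/2$ consecutive positive integers, all at most $n$. At most $m/2^k+1$ of them are divisible by $2^k$, and none are if $k>\log_2n$. Hence
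\[
\sum_u(2+\nu_2(u))\leq3m+\log_2n\leq\tfrac32s+\log_2n,
\]
and Burklund's theorem gives the assertion.

Suppose now that $x\in\pi_n\bbS$ vanishes in $\pi_n(Y_s/2^v)$. Its image in $\pi_nY_s$ is then $2^vz$ for some $z$. As $x$ is torsion, so is $z$, and therefore $2^vz=0$. So $x$ has Adams--Novikov filtration at least $s>g(n)$, and $x=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cohomotopy}]
With $s$ and $v$ as in Lemma \ref{lem:inject}, we have
\[
s+\left\lceil\tfrac12(n+s)\right\rceil+v-2\leq\tfrac12n+3g(n)+\log_2n+\tfrac32\leq r.
\]
The theorem now follows from Proposition \ref{prop:tower} and Lemma \ref{lem:inject}.
\end{proof}

\section{Homotopy spheres}

We turn to group actions. From here on $n\geq5$ and $\Sigma\in\Theta_n$.

\subsection{Summary}\label{ssec:gsummary}

Our main theorem is as follows.

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item If no odd multiple of $\Sigma$ lies in $bP_{n+1}$, then
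\[
\rk(\Sigma)<\tfrac12n+3g(n)+\log_2n+3.
\]
\item If $\alpha(\Sigma)\in\pi_nKO$ is nonzero, then $\rk(\Sigma)\leq\frac12n+2$.
\item Suppose that $\Sigma$ is exotic. If $\Sigma$ has odd order, or if $n\not\equiv1\pmod4$ and an odd multiple of $\Sigma$ lies in $bP_{n+1}$, then $\rk(\Sigma)=n$.
\tqed
\end{enumerate}
\end{theorem}

As $g(n)=o(n)$, this has the following consequence.

\begin{cor}
Fix $0<\epsilon<\frac12$. For all sufficiently large $n\not\equiv1\pmod4$, the following conditions on an exotic $n$-sphere $\Sigma$ are equivalent:
\begin{enumerate}
\item $\rk(\Sigma)\geq(\frac12+\epsilon)n$;
\item $\rk(\Sigma)=n$;
\item an odd multiple of $\Sigma$ bounds a parallelizable manifold.
\tqed
\end{enumerate}
\end{cor}

\begin{rmk}
We leave two questions open. When $n\equiv1\pmod4$, Theorem \ref{thm:main} does not treat the sum of an exotic Kervaire sphere with a sphere of odd order; these are the only exotic spheres it omits. Also, we do not know whether the coefficient $\frac12$ in Theorem \ref{thm:main}(1) is optimal for smooth actions. Example \ref{ex:sharp} shows this only for Theorem \ref{thm:cohomotopy}.
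\tqed
\end{rmk}

Subsection \ref{ssec:fixed} recalls what we need from Smith theory. The upper bounds (1) and (2) are proved in Subsection \ref{ssec:normal}, using a calculation from Subsection \ref{ssec:ko}. The actions required for (3) are built in Subsection \ref{ssec:constructions}.

\subsection{Fixed points}\label{ssec:fixed}

The material here is classical. Suppose that $A$ acts on $\Sigma$. For $H\subset A$, the fixed set $\Sigma^H$ is a submanifold with the mod $2$ homology of a sphere. Write $n(H)$ for its dimension, with $n(H)=-1$ if it is empty. For any $K\subset A$, Borel's formula \cite[Chapter XIII]{Bor60}, applied to the action of $A/K$ on $\Sigma^K$, states that
\begin{equation}\label{eq:borel}
n(K)-n(A)=\sum_{H\supset K,\ [A:H]=2}\left(n(H)-n(A)\right).
\end{equation}

\begin{lemma}\label{lem:smith}
Suppose that $A$ acts effectively on $\Sigma$. Then some subgroup of index at most $2$ has a fixed point. If $\Sigma$ is exotic, then $r\leq n$.
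\end{lemma}
\begin{proof}
Let $\mathcal H$ be the set of subgroups $H$ of index $2$ with $n(H)>n(A)$, and let $K$ be their intersection. By \eqref{eq:borel} we have $n(K)=n(1)=n$, so $K=1$ and $|\mathcal H|\geq r$. Each member of $\mathcal H$ has a fixed point, which gives the first claim. Moreover $r\leq|\mathcal H|\leq n-n(A)\leq n+1$.

Suppose that $r=n+1$. Then $n(A)=-1$, and $\mathcal H$ has $n+1$ members, each with $n(H)=0$. By \eqref{eq:borel}, the intersection of $n$ of them is generated by an involution whose fixed set is a connected hypersurface. This involution exchanges the two sides of the hypersurface, so $\Sigma$ is the double of a compact manifold $X$ with nonempty boundary. Being a retract of $\Sigma$ with $H_n(X)=0$, the manifold $X$ is contractible. Thus $\Sigma$ bounds the contractible manifold $X\times[0,1]$, and is standard by the $h$-cobordism theorem.
\end{proof}

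\subsection{Real $K$-theory}\label{ssec:ko}

Theorem \ref{thm:cohomotopy} has the following counterpart for $KO$.

\begin{prop}\label{prop:ko}
If $V$ is faithful and $r>\frac12n+1$, then the image of $\iota^\ast\colon\widetilde{KO}{}^0(BA^V)\to\pi_nKO$ is torsion-free.
\end{prop}
\begin{proof}
Use the characters $\lambda_i$ to regard $A$ as a subspace of $\bbF_2^n$. Its vectors of even weight form a subspace of dimension greater than $n/2$, which cannot be isotropic for the dot product. So $A$ contains two vectors of even weight whose dot product is $1$. They generate a subgroup $H$ of rank $2$, and each of the three nontrivial characters of $H$ occurs in $V$ with odd multiplicity.

We now use Balderrama's calculation of the equivariant coefficient ring of $KO_H$ \cite[\S3.1.2 and Lemma 2.2.4]{Bal22}. For such a representation, it shows that $\widetilde{KO}{}^\ast_H(S^V)$ is generated over $\pi_\ast KO\otimes RO(H)$ by a single class. The complexification of this class is a product of Bott classes with a class whose underlying nonequivariant element is $2$. So the image of the forgetful map $\widetilde{KO}{}^\ast_H(S^V)\to\widetilde{KO}{}^\ast(S^n)$ is the ideal of $\pi_\ast KO$ generated by an element $u$ with complexification $\pm2\beta^i$, where $\beta\in\pi_2KU$ is the Bott element. Such a $u$ is either twice a generator of some $\pi_{8k}KO$ or a generator of some $\pi_{8k+4}KO$. In both cases $\eta u=0$, so this ideal is torsion-free.

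Finally, $\iota$ factors through $BH^V$. The Atiyah--Segal completion theorem \cite{AS69} identifies the $KO$-cohomology of the skeleta of $BH^V$, as a pro-group, with the system of quotients of $\widetilde{KO}{}^\ast_H(S^V)$ by powers of the augmentation ideal. This persists after localizing at $2$. Hence the image of $\iota^\ast$ is contained in the image of the forgetful map.
\end{proof}

\subsection{Normal invariants}\label{ssec:normal}

The normal invariant is a homomorphism
\[
\nu\colon\Theta_n\to\pi_n(G/O),
\]
and its kernel is $bP_{n+1}$ by the surgery exact sequence \cite{KM63,Wal99}. The next lemma is of a standard type; compare \cite{Sch75} and \cite[Corollary 3.3]{KQW26}.

\begin{lemma}\label{lem:extend}
Suppose that $A$ acts on $\Sigma$ with a fixed point, and let $V$ be the tangent representation there. Then $\nu(\Sigma)\colon S^n\to G/O$ extends over $BA^V$.
\end{lemma}
\begin{proof}
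Collapsing the complement of an invariant disc about the fixed point gives an equivariant map $\Sigma\to S^V$. We may take it to be smooth, and we orient $V$ so that it has degree $1$. Let $A$ act freely on $Z_m=(S^m)^r$ through the antipodal maps. We obtain maps
\[
\Sigma\times_AZ_m\to S^V\times_AZ_m
\]
of smooth bundles over $Z_m/A$. These are homotopy equivalences on fibers, and so are homotopy equivalences of closed manifolds. They have normal invariants $\nu_m\in[S^V\times_AZ_m,G/O]$.

A map of bundles is transverse to the part of the target lying over any submanifold of the base. Therefore $\nu_m$ restricts to $\nu_{m-1}$, and restricts to $\nu(\Sigma)$ on a fiber. By the Milnor exact sequence, the $\nu_m$ are the restrictions of a class on $S^V\times_AEA$. Using the infinite loop structure on $G/O$, subtract from this class the pullback of its restriction to the section $BA$ at infinity. The result is unchanged on a fiber and trivial on the section, so it factors through $BA^V$.
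\end{proof}

We also need Sullivan's splittings, for which see \cite[Chapter 5]{MM79}. Let $e\colon(G/O)_{(2)}\to BSO_{(2)}$ be the map defined by the Atiyah--Bott--Shapiro orientation, and let $\operatorname{cok}J$ be its fiber. There are equivalences of spaces
\[
(G/O)_{(2)}\simeq BSO_{(2)}\times\operatorname{cok}J,\qquad SG_{(2)}\simeq\operatorname{im}J\times\operatorname{cok}J,
\]
the first of which may be taken to have first component $e$. Projecting to $\operatorname{cok}J$ and including into $SG_{(2)}\simeq(Q_0S^0)_{(2)}$ gives a map
\[
\rho\colon(G/O)_{(2)}\to\Omega^\infty\bbS,
\]
and $e$ and $\rho$ are jointly injective on homotopy groups. The composite of $e$ with $SG\to G/O$ induces the unit $\pi_n\bbS\to\pi_nKO$, so $e_\ast\nu(\Sigma)=\alpha(\Sigma)$.

\begin{proof}[Proof of Theorem \ref{thm:main}(1) and (2)]
By Lemma \ref{lem:smith}, there is an effective action on $\Sigma$, with a fixed point, of a group $A$ of rank $r\geq\rk(\Sigma)-1$. The tangent representation $V$ is faithful, as $\Sigma$ is connected. By Lemma \ref{lem:extend}, the classes $e_\ast\nu(\Sigma)\in\pi_nKO$ and $\rho_\ast\nu(\Sigma)\in\pi_n\bbS$ both extend over $BA^V$.

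Suppose that $\rk(\Sigma)>\frac12n+2$. The class $e_\ast\nu(\Sigma)=\alpha(\Sigma)$ is torsion, because $\Theta_n$ is finite. It therefore vanishes by Proposition \ref{prop:ko}, which proves (2).

Suppose further that $\rk(\Sigma)\geq\frac12n+3g(n)+\log_2n+3$. Then $\rho_\ast\nu(\Sigma)$ vanishes too, by Theorem \ref{thm:cohomotopy}. So $\nu(\Sigma)$ is zero after localizing at $2$, and an odd multiple of $\Sigma$ lies in $bP_{n+1}$. This proves (1).
\end{proof}

\subsection{Constructions}\label{ssec:constructions}

Let $A\subset SO(n+1)$ be the group of diagonal matrices, which has rank $n$. We modify its linear action on $S^n$ by standard methods of surgery theory.

\begin{lemma}\label{lem:form}
There is a symmetric $8\times8$ matrix $Q$ over $\bbZ[A]$, with determinant $1$ and diagonal entries in $2\bbZ[A]$, such that the signatures of the integral matrices $\chi(Q)$ for $\chi\in A^\vee$ sum to $8$.
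\end{lemma}
\begin{proof}
Let $H$ be the matrix of a sum of four hyperbolic planes. Even unimodular forms over the $2$-adic integers $\bbZ_2$ are classified by their rank and their determinant modulo squares. So there is $U\in GL_8(\bbZ_2)$ with $U^TE_8U=H$. We have $\det U=\pm1$, and may arrange $\det U=1$ by exchanging the basis vectors of one hyperbolic plane. As $SL_8(\bbZ)\to SL_8(\bbZ/2|A|)$ is surjective, there is an integral matrix $E$ which is equivalent to $E_8$ and congruent to $H$ modulo $2|A|$. Put
\[
Q=H+\frac{E-H}{|A|}\sum_{a\in A}a.
\]
Its diagonal entries lie in $2\bbZ[A]$. We have $\chi(Q)=E$ for the trivial character and $\chi(Q)=H$ for the others. This gives both the determinant and the signatures.
\end{proof}

\begin{lemma}\label{lem:bp}
If $n=4k-1$, then $A$ acts effectively, preserving orientation, on every element of $bP_{n+1}$.
\end{lemma}
\begin{proof}
We follow the construction in Wall's realization theorem \cite[Theorem 5.8]{Wal99}. Let $X\subset S^n$ be the set of points with trivial stabilizer. It is the complement of finitely many subspheres of codimension at least $2$, so it is connected. Choose a ball in $X$ disjoint from its translates. In it choose a trivial link of $(2k-1)$-spheres $S_1,\ldots,S_8$, with the standard framings. The translates $aS_i$ form an invariant framed link. Record its linking numbers in the symmetric matrix over $\bbZ[A]$ with entries
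\[
\sum_{a\in A}\operatorname{lk}(S_i,aS_j)\,a,
\]
where self-linking is defined by the framing. Initially this matrix is zero.

Given $i$, $j$, and $a$, we may push a finger of $S_i$ along an arc in $X$ and once through $aS_j$. Choosing the arc to embed in $X/A$ allows this to be done equivariantly. This is a regular homotopy of framed immersions. If $i\neq j$ it changes the $(i,j)$ and $(j,i)$ entries by $\pm a$, and if $i=j$ it changes the $(i,i)$ entry by $\pm2a$. Either sign can be achieved. After finitely many such moves, the linking matrix is the matrix $Q$ of Lemma \ref{lem:form}.

Attach $2k$-handles to $D^{n+1}$ along the resulting link, and round corners equivariantly. This gives a smooth manifold $N$ with an effective, orientation-preserving action of $A$. It is parallelizable, as each framed attaching sphere is regularly homotopic to the standard one. Its intersection form is the integral form underlying $Q$. This is unimodular, and over $\bbR$ it is equivalent to $\bigoplus_\chi\chi(Q)$, so it has signature $8$. As $k\geq2$, the boundary of $N$ is simply connected. Thus $\partial N$ is a homotopy sphere, and it generates $bP_{n+1}$ \cite{KM63}. Using block sums of copies of $Q$ produces all of its multiples.
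\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Recall that $bP_{n+1}=0$ for even $n$. Under either hypothesis we may therefore write $\Sigma=\Sigma_0\#\Sigma_1$, where $\Sigma_1$ has odd order, and either $\Sigma_0=S^n$ or else $n\equiv3\pmod4$ and $\Sigma_0\in bP_{n+1}$. By Lemma \ref{lem:bp}, the group $A$ acts effectively on $\Sigma_0$, preserving orientation. As $\Sigma_1$ has odd order, it equals $|A|\cdot\Sigma_2$ for some $\Sigma_2\in\Theta_n$. Forming the connected sum of $\Sigma_0$ with a copy of $\Sigma_2$ at each point of a free orbit gives an effective action of $A$ on $\Sigma$. So $\rk(\Sigma)\geq n$, and Lemma \ref{lem:smith} gives the reverse inequality.
\end{proof}

The proof of Theorem \ref{thm:main} is now complete.

\begin{thebibliography}{GIKR22}

\bibitem[AS69]{AS69}
M.~F. Atiyah and G.~B. Segal, \emph{Equivariant $K$-theory and completion}, J. Differential Geom. \textbf{3} (1969), 1--18.

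\bibitem[Bal22]{Bal22}
W.~Balderrama, \emph{$K$-theory equivariant with respect to an elementary abelian $2$-group}, arXiv preprint, January 2022.

\bibitem[Bor60]{Bor60}
A.~Borel, \emph{Seminar on transformation groups}, Ann. of Math. Studies 46, Princeton University Press, 1960.

\bibitem[Bur22]{Bur22}
R.~Burklund, \emph{How big are the stable homotopy groups of spheres?}, with an appendix joint with A.~Senger, arXiv:2203.00670.

\bibitem[DHS88]{DHS88}
E.~S. Devinatz, M.~J. Hopkins, and J.~H. Smith, \emph{Nilpotence and stable homotopy theory I}, Ann. of Math. \textbf{128} (1988), 207--241.

\bibitem[GIKR22]{GIKR22}
B.~Gheorghe, D.~C. Isaksen, A.~Krause, and N.~Ricka, \emph{$\bbC$-motivic modular forms}, J. Eur. Math. Soc. \textbf{24} (2022), 3597--3628.

\bibitem[HH69]{HH69}
W.-C. Hsiang and W.-Y. Hsiang, \emph{The degree of symmetry of homotopy spheres}, Ann. of Math. \textbf{89} (1969), 52--67.

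\bibitem[HK17]{HK17}
J.~Holler and I.~Kriz, \emph{On $RO(G)$-graded equivariant ``ordinary'' cohomology where $G$ is a power of $\bbZ/2$}, Algebr. Geom. Topol. \textbf{17} (2017), 741--763.

\bibitem[KM63]{KM63}
M.~A. Kervaire and J.~W. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. \textbf{77} (1963), 504--537.

\bibitem[KQW26]{KQW26}
N.~J. Kuhn, J.~D. Quigley, and O.~H. Wang, \emph{Exotic representation spheres}, arXiv:2612.27664.

\bibitem[Lan70]{Lan70}
P.~S. Landweber, \emph{Coherence, flatness and cobordism of classifying spaces}, Proceedings of the Advanced Study Institute on Algebraic Topology, Aarhus, 1970, 256--269.

\bibitem[LY74]{LY74}
H.~B. Lawson and S.-T. Yau, \emph{Scalar curvature, non-abelian group actions, and the degree of symmetry of exotic spheres}, Comment. Math. Helv. \textbf{49} (1974), 232--244.

\bibitem[Mat18]{Mat18}
A.~Mathew, \emph{Examples of descent up to nilpotence}, Geometric and topological aspects of the representation theory of finite groups, Springer, 2018, 269--311.

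\bibitem[MM79]{MM79}
I.~Madsen and R.~J. Milgram, \emph{The classifying spaces for surgery and cobordism of manifolds}, Ann. of Math. Studies 92, Princeton University Press, 1979.

\bibitem[RWY98]{RWY98}
D.~C. Ravenel, W.~S. Wilson, and N.~Yagita, \emph{Brown--Peterson cohomology from Morava $K$-theory}, $K$-Theory \textbf{15} (1998), 147--199.

\bibitem[Sch72]{Sch72}
R.~Schultz, \emph{$Z_2$-torus actions on homotopy spheres}, Lecture Notes in Math. 298, Springer, 1972, 117--118.

\bibitem[Sch74]{Sch74}
R.~Schultz, \emph{Differentiable $Z_p$ actions on homotopy spheres}, Bull. Amer. Math. Soc. \textbf{80} (1974), 961--964.

\bibitem[Sch75]{Sch75}
R.~Schultz, \emph{Differentiable group actions on homotopy spheres I. Differential structure and the knot invariant}, Invent. Math. \textbf{31} (1975), 105--128.

\bibitem[Swa02]{Swa02}
E.~Swartz, \emph{Matroids and quotients of spheres}, Math. Z. \textbf{241} (2002), 247--269.

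\bibitem[Wal99]{Wal99}
C.~T.~C. Wall, \emph{Surgery on compact manifolds}, second edition, Math. Surveys and Monographs 69, American Mathematical Society, 1999.

\end{thebibliography}

\end{document}
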